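# The sharp Sobolev trace inequality on nonnegatively curved manifolds with convex boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the sharp Escobar–Beckner trace inequalities of the unit ball hold on every compact manifold with nonnegative sectional curvature and boundary principal curvatures at least 1. The result covers all dimensions and all exponents up to the critical one, and only the ball has nonconstant extremals. X. Wang proposed to derive these inequalities from a uniqueness conjecture for their Euler–Lagrange equation. We show that uniqueness fails on convex Euclidean domains in an explicit range of exponents, which is the whole range when $n\ge18$.

## 1. Introduction

Let $(M^n,g)$, $n\ge2$, be a smooth compact connected manifold with nonempty boundary $\Sigma$. Let $\nu$ be the outer normal, $\mathrm{II}(X,Y)=\langle\nabla_X\nu,Y\rangle$ the second fundamental form, and $\sigma$ the surface measure. Throughout,
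$$p=q+1,\qquad 1<q\le \tfrac{n}{n-2}\quad(q<\infty\text{ if }n=2),\qquad \|u\|_r=\Big(\frac1{|\Sigma|}\int_\Sigma|u|^r\Big)^{1/r}.$$
On the unit ball, Escobar [9] and Beckner [2] proved the sharp inequality
$$\|u\|_p^2\le\|u\|_2^2+\frac{p-2}{|\Sigma|}\int_M|\nabla u|^2,\qquad u\in H^1(M).\tag{1}$$

The analogous inequality on the sphere extends to closed manifolds with $\mathrm{Ric}\ge n-1$ [3]. Wang [18] proposed a boundary version. He conjectured that if $\mathrm{Ric}\ge0$, $\mathrm{II}\ge1$ and $0<\lambda\le\frac1{q-1}$, then positive solutions of
$$\Delta u=0\ \text{ in }M,\qquad \partial_\nu u+\lambda u=u^q\ \text{ on }\Sigma\tag{2}$$
are constant, apart from the critical bubbles on the ball. This would imply (1) on $M$.

### Previous results

* The conjecture holds for $n=2$ (Guo–Hang–Wang [13]) and on the ball (Gu–Li [12]). Cai [5] obtained partial results with a non-sharp range of $\lambda$.
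* Suppose $\sec\ge0$ and $\mathrm{II}\ge1$. Xia–Xiong [20] proved that the first nonzero Steklov eigenvalue is at least 1, which is the linearization of (1) at $u=1$. Guo–Hang–Wang [13] proved uniqueness, and hence (1), for $n\le8$ and $q\le\frac{4n}{5n-9}$. To my knowledge this is the best previous result on (1), even for general convex domains in $\mathbb R^n$. It never reaches the critical exponent.
* Under $\mathrm{Ric}\ge0$ and $\mathrm{II}\ge1$ alone, the Steklov bound fails for $n\ge3$ (Sun–Wang–Wang [17]; also Girouard–Hélière [11] for $n=3$). Hence (1) fails in that class for every $p$.
* Jiang–Sun [14] showed that uniqueness fails even on convex Euclidean domains, for $(q,\lambda)$ in an unspecified neighborhood of $(\frac n{n-2},\frac{n-2}2)$.

It thus remained open whether (1) holds when $\sec\ge0$, and the proposed route through uniqueness is closed.

### New results

**Theorem 1.** *Assume $\sec\ge0$ and $\mathrm{II}\ge1$. Then (1) holds for every $n\ge2$ and every $p$ in the range above. A nonconstant $u$ gives equality if and only if $n\ge3$, $p=\frac{2(n-1)}{n-2}$, $M$ is isometric to the Euclidean unit ball, and $u=c|x-x_0|^{2-n}$ with $c\neq0$ and $|x_0|>1$.*

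Letting $p\downarrow2$ gives, in every dimension,
$$\int_\Sigma u^2\log\frac{u^2}{\|u\|_2^2}\le2\int_M|\nabla u|^2 .$$
The scalar curvature satisfies $R\ge0$, and $H=\operatorname{tr}\mathrm{II}\ge n-1$. So for $n\geq3$ the critical case gives a sharp bound for Escobar's Yamabe invariant:
$$\inf_u\frac{\int_M\big(\frac{4(n-1)}{n-2}|\nabla u|^2+Ru^2\big)+2\int_\Sigma Hu^2}{\big(\int_\Sigma|u|^{\frac{2(n-1)}{n-2}}\big)^{\frac{n-2}{n-1}}}\ \ge\ 2(n-1)|\Sigma|^{\frac1{n-1}}.$$

The next theorem strengthens [14]. In particular, some restriction on the dimension in the uniqueness theorem of [13] is unavoidable.

**Theorem 2.** *Let $n\ge3$. In each of the following cases there is a smooth bounded convex domain in $\mathbb R^n$ with $\mathrm{II}\ge1$ on which (2) has a nonconstant positive solution.*

*(a) $\max\{1,\frac{8n}{9(n-2)}\}<q\le\frac n{n-2}$ and $\lambda_0<\lambda\le\frac1{q-1}$, for some $\lambda_0(n,q)<\frac1{q-1}$. For $n\ge18$ this covers every $q\in(1,\frac n{n-2}]$.*

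*(b) $q=\frac n{n-2}$ and $\lambda$ is any number in $(0,\frac{n-2}2]$.*

As a by-product we obtain a Liouville theorem valid in all dimensions.

**Theorem 3.** *Assume $n\ge3$, $\sec\ge0$ and $\mathrm{II}\ge1$. If $1<q\le\frac{n-1}{n-2}$ and $0<\lambda\le\frac1{2(q-1)}$, then every positive solution of (2) is constant.*

I do not decide uniqueness at $\lambda=\frac1{q-1}$ in the remaining range $\max\{1,\frac{4n}{5n-9}\}<q\le\frac{8n}{9(n-2)}$, which is nonempty for $3\le n\le17$.

### Method

Zhou [21] classified the positive critical points of the $W^{1,m}$ trace inequality on the half-space by pairing two identities for the $m$-harmonic flux. A Bochner-type identity of Serrin–Zou [16] controls the interior. A Pohozaev identity, for a vector field normal to the boundary, controls the boundary terms. For $m=2$, such pairings also appear in [12, 13, 20].

Applied to solutions of (2), this pairing is designed to prove uniqueness, which is false here. We work instead with an *auxiliary* Neumann problem, with $m=\infty$ and boundary flux $u^p-\|u\|_p^p$. That problem is $L^1$ optimal transport from $\Sigma$ to $\Sigma$ (cf. [10]). Its flow lines are geodesic chords, and two estimates can be used on each chord separately. The first, (6) below, resembles the Bochner identity. The second, Lemma 4, resembles the Pohozaev identity for the weight of Xia–Xiong. Together they reduce (1) to a sharp inequality on a two-point space. No limit $m\to\infty$ is taken.

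The decomposition in Section 3 is a boundary version of Klartag's needle decomposition [15]. Boundary-to-boundary transport in Euclidean domains was studied by Dweik–Santambrogio [8]. The use of intersections of unit balls and of the Kelvin transform in Section 6 is due to Jiang–Sun [14].

We use the following regularity fact throughout. A nonnegative nonzero $H^1$ weak solution of (2) is smooth and positive on $M$. This follows from Cherrier [6], the strong maximum principle and Hopf's lemma.

## 2. Chords

In Sections 2–5 we assume $\sec\ge0$ and $\mathrm{II}\ge1$. Let $d$ be the distance of $M$.

Embed $M$ in a closed Riemannian $n$-manifold $\hat M$. Since $\mathrm{II}>0$, the nearest-point retraction of a small neighborhood of $M$ onto $M$ does not increase length. So shortest paths in $M$ are geodesics, and $d$ agrees with the distance of $\hat M$ for nearby points.

A geodesic tangent to $\Sigma$ leaves $M$ at once in both directions. Hence a shortest path between distinct points of $\Sigma$ is a **chord**: a unit-speed geodesic $\gamma:[0,\ell]\to M$ meeting $\Sigma$ exactly at its endpoints, and transversally. Put
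$$c_0=-\langle\gamma'(0),\nu\rangle>0,\qquad c_1=\langle\gamma'(\ell),\nu\rangle>0.$$

**Lemma 4.** *Every chord satisfies $\ell\le2c_0$ and $\ell\le2c_1$.*

*Proof.* Let $\rho=d(\cdot,\Sigma)$. Focal points of $\Sigma$ occur within distance 1, so $\rho\le1$. Fix $\kappa\in(0,1)$ and put $V=\rho-\kappa\rho^2/2$. We show that $V(\gamma(s))+\kappa s^2/2$ is concave. This is the comparison used in [20].

Fix $s_0\in(0,\ell)$. Let $\eta:[0,\rho_0]\to M$ be a shortest path from $\Sigma$ to $\gamma(s_0)$. Write $\gamma'(s_0)=a\eta'(\rho_0)+E(\rho_0)$, with $E$ parallel and normal along $\eta$. Vary $\eta$ through curves from $\Sigma$ to $\gamma(s)$, with normal variation field $\frac{1-\kappa t}{1-\kappa\rho_0}E(t)$.

Their lengths satisfy $L(s)\ge\rho(\gamma(s))$, $L(s_0)=\rho_0$ and $L'(s_0)=a$. The second variation formula, with $\sec\ge0$ and $\mathrm{II}\ge\kappa$, gives
$$L''(s_0)\le\frac{\kappa^2\rho_0-\kappa}{(1-\kappa\rho_0)^2}|E|^2=-\frac{\kappa|E|^2}{1-\kappa\rho_0}.$$
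Thus $L-\kappa L^2/2$ touches $V\circ\gamma$ from above at $s_0$, with second derivative at most $-\kappa(|E|^2+a^2)=-\kappa$. This proves the concavity.

The concave function has value $0$ and derivative $c_0$ at $s=0$, and value $\kappa\ell^2/2$ at $s=\ell$. Hence $\kappa\ell^2/2\le c_0\ell$. Let $\kappa\to1$. Reversing $\gamma$ gives the other bound. ∎

## 3. Decomposition into chords

**Proposition 5.** *Let $f\in C(\Sigma)$, $f\not\equiv0$, $\int_\Sigma f=0$, and put $\mu=f_+\sigma$. There is a Borel set $D\subset\{f>0\}$ of full $\mu$-measure with the following data, Borel in $x\in D$: a chord $\gamma_x:[0,\ell_x]\to M$ from $x$ to a point $Tx\in\{f<0\}$, and a smooth function $h_x>0$ on $[0,\ell_x]$. They satisfy:*

*(i) $T_\#\mu=f_-\sigma$.*

*(ii) If $U$ is the union of the open chords, then for Borel $\chi\ge0$,*
$$\int_U\chi=\int_D\int_0^{\ell_x}\chi(\gamma_x(s))\,h_x(s)\,ds\,d\mu(x).$$

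*(iii) $h_x^{1/(n-1)}$ is concave, $h_x(0)=c_0/f(x)$, and $h_x(\ell_x)=c_1/|f(Tx)|$.*

*Proof.* **Step 1: the chords.** By Kantorovich duality there are a coupling $\pi$ of $f_+\sigma$ and $f_-\sigma$, and a 1-Lipschitz function $\phi$ on $M$, such that $\pi$ is concentrated on
$$\Gamma=\{(x,y)\in\Sigma^2:\ f(x)>0>f(y),\ \phi(x)-\phi(y)=d(x,y)\}.$$
Let $(x,y)\in\Gamma$ and let $\gamma$ be a shortest path from $x$ to $y$. Then $\phi(\gamma(s))=\phi(x)-s$.

For small $s>0$, the function $\phi(\gamma(s))+d(\cdot,\gamma(s))$ is smooth near $x$ and touches $\phi$ from above at $x$. So if $\phi|_\Sigma$ is differentiable at $x$, then $|\nabla^\Sigma\phi(x)|<1$ and
$$\gamma'(0)=-\nabla^\Sigma\phi-\sqrt{1-|\nabla^\Sigma\phi|^2}\;\nu.\tag{3}$$
Thus $x$ determines $\gamma$ and $y$. Likewise, $y$ determines $x$ if $\phi|_\Sigma$ is differentiable at $y$.

By Rademacher's theorem and inner regularity, $\pi$ is concentrated on a $\sigma$-compact set of pairs in $\Gamma$ with both differentiability properties. This set is the graph of an injective Borel map $T:D\to\Sigma$, and (i) follows.

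At an interior point $\gamma_x(s)$, the function $\phi$ is touched from above and below by $\phi(\gamma_x(s\pm\epsilon))\pm d(\cdot,\gamma_x(s\pm\epsilon))$. So it is differentiable there, with gradient $-\gamma_x'(s)$. Two open chords that meet therefore have the same tangent and coincide. Hence $(x,s)\mapsto\gamma_x(s)$ is injective for $0<s<\ell_x$.

**Step 2: regularity.** For large $j$ put
$$\phi_j(z)=\min\{\phi(y)+d(z,y):\ y\in\Sigma,\ f(y)\le-1/j\}.$$
Then $\phi_j\ge\phi$, with equality on $D_j=\{x\in D:f(Tx)\le-1/j\}$.

The restriction of $\phi_j$ to $\{f>0\}\subset\Sigma$ is locally semiconcave. Indeed, at each such $z$ it is touched from above by $\phi_j(z')+d(\cdot,z')$, where $z'$ lies on a shortest path to a minimizing $y$, at a small distance from $z$ that depends only on $j$. These functions have uniformly bounded Hessians near $z$.

A semiconcave function has a second-order Taylor expansion almost everywhere (Alexandrov). It also agrees with a $C^2$ function outside a set of arbitrarily small measure [1]. At almost every point of the coincidence set, the two expansions agree. So, after removing a null set, $D$ is a countable disjoint union of compact sets $D'$ with the following property: for some $j$ and some $\psi\in C^2(\Sigma)$,
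$$D'\subset D_j,\qquad \phi_j(z)-\psi(z)=o(d(z,x)^2)\quad\text{as }\Sigma\ni z\to x,\ \text{ for each }x\in D'.\tag{4}$$

Near $D'$ define the $C^1$ maps
$$\xi=-\nabla^\Sigma\psi-\sqrt{1-|\nabla^\Sigma\psi|^2}\,\nu,\qquad \Phi(z,s)=\exp_z(s\xi(z)).$$
By (3) and (4), $\Phi(x,\cdot)=\gamma_x$ for $x\in D'$. By transversality, the exit point $\bar T(z)$ of the geodesic $\Phi(z,\cdot)$ is a $C^1$ extension of $T|_{D'}$.

**Step 3: the Jacobian.** Fix $x\in D'$ and write $\gamma=\gamma_x$, $\ell=\ell_x$. For $e\in T_x\Sigma$, let $Y_e(s)$ be the part of $D_z\Phi(x,s)e$ normal to $\gamma'$. It is a Jacobi field with $Y_e(0)=e^\perp$ and $Y_e'(0)=\nabla_e\xi$. The form
$$\langle Y_e'(0),Y_{e'}(0)\rangle=-\nabla^2_\Sigma\psi(e,e')-c_0\,\mathrm{II}(e,e')\tag{5}$$
is symmetric.

Let $\mathbf Y(s)$ be the matrix of $e\mapsto Y_e(s)$, in an orthonormal basis of $T_x\Sigma$ and a parallel orthonormal frame of $\gamma'^\perp$. Put $J=\det\mathbf Y$, oriented so that $J(0)=c_0$. The Jacobian of $\Phi$ is $|J|$. The orthogonal projection $T_{Tx}\Sigma\to\gamma'(\ell)^\perp$ has Jacobian $c_1$, so $|J(\ell)|=c_1\operatorname{Jac}\bar T(x)$.

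We claim that $J>0$ on $[0,\ell)$. This is the usual index form argument, as in [4]. Every curve from $z\in\Sigma$ to $Tx$ has length at least $\phi_j(z)-\phi(Tx)$, with equality for $\gamma$. By (4), (5) and the second variation formula,
$$I(Y):=\int_0^\ell\big(|Y'|^2-\langle R(Y,\gamma')\gamma',Y\rangle\big)\,ds+\langle Y_e'(0),Y_e(0)\rangle\ge0$$
for every piecewise smooth normal field $Y$ with $Y(0)=e^\perp$ and $Y(\ell)=0$.

Suppose $Y_e(s_0)=0$ with $0<s_0<\ell$. The field equal to $Y_e$ on $[0,s_0]$ and to $0$ afterwards has $I=0$. It minimizes $I$, so it has no corner, and $Y_e'(s_0)=0$. Thus $Y_e\equiv0$ and $e=0$, which proves the claim.

The matrix $S=\mathbf Y'\mathbf Y^{-1}$ is symmetric by (5), and satisfies $S'+S^2+R(\cdot,\gamma')\gamma'=0$. Since $J'/J=\operatorname{tr}S$, we get
$$\big(J^{\frac1{n-1}}\big)''=-\frac{J^{\frac1{n-1}}}{n-1}\Big(\Big|S-\frac{\operatorname{tr}S}{n-1}\mathrm{Id}\Big|^2+\mathrm{Ric}(\gamma',\gamma')\Big)\le0.\tag{6}$$

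**Step 4: conclusion.** For Borel $E\subset D'$, property (i), the injectivity of $T$ and the area formula give
$$\int_Ef\,d\sigma=\int_{T(E)}|f|\,d\sigma=\int_E|f\circ T|\operatorname{Jac}\bar T\,d\sigma.$$
So $\operatorname{Jac}\bar T(x)=f(x)/|f(Tx)|$ outside a null set, which we remove from $D$. Put $h_x=J/f(x)$. Then (iii) holds, and (ii) is the area formula for $\Phi$, summed over the sets $D'$. ∎

For $\alpha,A,B>0$ define the mean
$$\mathcal M_\alpha(A,B)=\int_0^1\big((1-t)A^{-\alpha}+tB^{-\alpha}\big)^{-1/\alpha}dt.$$
It is increasing in each variable and homogeneous of degree one. By convexity it is at most $(A+B)/2$.

**Corollary 6.** *In the setting of Proposition 5, let $0<\alpha\le\frac1{n-1}$ and $u\in C^1(M)$. Then*
$$\int_M|\nabla u|^2\ge\int_D\frac{(u(x)-u(Tx))^2}{2\,\mathcal M_\alpha(f(x),|f(Tx)|)}\,d\mu(x).\tag{7}$$

*Proof.* Fix $x$ and put $A=f(x)$, $B=|f(Tx)|$. By (iii), $h^\alpha$ is concave. With Lemma 4 this gives
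$$h(t\ell)^\alpha\ge(1-t)\Big(\frac\ell{2A}\Big)^\alpha+t\Big(\frac\ell{2B}\Big)^\alpha,\qquad0\le t\le1.\tag{8}$$
Hence $\int_0^\ell h^{-1}\le2\mathcal M_\alpha(A,B)$. By Cauchy–Schwarz,
$$(u(x)-u(Tx))^2\le\int_0^\ell h^{-1}\,ds\int_0^\ell\big((u\circ\gamma)'\big)^2h\,ds\le2\mathcal M_\alpha(A,B)\int_0^\ell|\nabla u|^2(\gamma(s))\,h\,ds.$$
Divide by $2\mathcal M_\alpha(A,B)$, integrate in $x$, and use (ii). ∎

## 4. Proof of Theorem 1

### 4.1 A two-point inequality

As $p\downarrow2$, the next lemma becomes the two-point logarithmic Sobolev inequality of [7].

**Lemma 7.** *Let $p>2$, $\alpha=1-2/p$ and $m_0,m_1,a,b>0$. Put $K=\dfrac{p-2}{2\mathcal M_\alpha(1/m_0,1/m_1)}$. Then*
$$K(a-b)^2+m_0a^2+m_1b^2\ge(m_0+m_1)^{1-2/p}(m_0a^p+m_1b^p)^{2/p}.\tag{9}$$
*Equality holds only if $a=b$ or $a/b=(m_1/m_0)^{2/p}$.*

*Proof.* Let $\beta=p/2>1$. By homogeneity in $(m_0,m_1)$ and in $(a,b)$, we may assume
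$$m_0=e^{\beta\tau},\quad m_1=e^{-\beta\tau},\quad a=e^{(t-\tau)/2},\quad b=1/a.$$
Direct integration gives $K=\sinh((\beta-1)\tau)/\sinh\tau$. Such quotients are read as limits when $\tau=0$. Half the left side of (9) equals
$$K(\cosh(t-\tau)-1)+\cosh(t+(\beta-1)\tau)=\cosh\beta\tau+\frac{\sinh\beta\tau}{\sinh\tau}(\cosh t-\cosh\tau).$$
Half the right side equals $(\cosh\beta\tau)^{1-1/\beta}(\cosh\beta t)^{1/\beta}$.

Define $G$ on $[1,\infty)$ by $G(\cosh t)=(\cosh\beta t)^{1/\beta}$. Then
$$G'(\cosh t)=(\cosh\beta t)^{1/\beta-1}\frac{\sinh\beta t}{\sinh t},$$
and (9) reads
$$G(\cosh t)\le G(\cosh\tau)+G'(\cosh\tau)(\cosh t-\cosh\tau).$$
For $t>0$ we have $\sinh\beta t>\beta\sinh t$, so
$$\frac d{dt}\log G'(\cosh t)=\frac1{\cosh\beta t}\Big(\frac\beta{\sinh\beta t}-\frac{\cosh((\beta-1)t)}{\sinh t}\Big)<0.$$
Thus $G$ is strictly concave. Hence (9) holds, with equality only for $t=\pm\tau$. ∎

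### 4.2 The inequality

Our range of exponents gives $0<\alpha:=1-2/p\le\frac1{n-1}$. By density, and by replacing $u$ with $\sqrt{u^2+\epsilon}$, we may assume that $u$ is smooth and positive. Normalize $\|u\|_p=1$ and put $f=u^p-1$ on $\Sigma$. If $f\equiv0$, then (1) is trivial.

Otherwise apply Proposition 5. For $x\in D$ put
$$a=u(x)>1,\quad b=u(Tx)<1,\quad m_0=\frac1{a^p-1},\quad m_1=\frac1{1-b^p}.$$
Then $m_0a^p+m_1b^p=m_0+m_1$, so the right side of (9) equals $m_0+m_1$. By (7), (9) and (i),
$$(p-2)\int_M|\nabla u|^2\ge\int_D\Big(\frac{1-u(x)^2}{f(x)}+\frac{1-u(Tx)^2}{|f(Tx)|}\Big)d\mu=\int_{\{f\ne0\}}(1-u^2)\,d\sigma.$$
Since $u=1$ on $\{f=0\}$, the last integral is $|\Sigma|(1-\|u\|_2^2)$. This proves (1).

### 4.3 Equality

Let $u$ be a nonconstant extremal. Its trace is nonzero, so we normalize $\|u\|_p=1$. Both $u$ and $|u|$ are extremals, and hence weak solutions of
$$\Delta u=0,\qquad(p-2)\partial_\nu u+u=|u|^{p-2}u.\tag{10}$$
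So $|u|$ is smooth and positive, and we may assume $u>0$. Since $u$ is harmonic and nonconstant, $f\not\equiv0$.

Every inequality in §4.2 and Corollary 6 is now an equality. Thus $\nabla u=0$ almost everywhere outside $U$. Moreover, on $\mu$-almost every chord:

* $\nabla u$ is parallel to $\gamma'$, and $h\,(u\circ\gamma)'$ is constant;
* equality holds in (8);
* $a/b=(m_1/m_0)^{2/p}=(h(\ell)/h(0))^{2/p}$.

So $h^\alpha$ is affine and strictly increasing. Since $h^{1/(n-1)}$ is concave, this forces $\alpha=\frac1{n-1}$. Hence $n\ge3$ and $p$ is critical.

Now $h=c(s+r)^{n-1}$ for some $r>0$, and $u\circ\gamma=c'(s+r)^{2-n}+c''$. The third condition reads $ar^{n-2}=b(\ell+r)^{n-2}$, which gives $c''=0$. Therefore $w=u^{-1/(n-2)}$ is affine along the chord, and $\nabla w$ is a constant multiple of $\gamma'$ there. Thus
$$\nabla|\nabla w|^2=2\nabla_{\nabla w}\nabla w=0$$
almost everywhere in $U$. The same holds wherever $\nabla u=0$. So $|\nabla w|$ is a positive constant on $M$.

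Put $v=w^2$ and $P=|\nabla v|^2/(2v)=2|\nabla w|^2$. Harmonicity of $u$ means $\Delta v=nP$. Bochner's formula then gives the Serrin–Zou identity
$$\operatorname{div}(v^{2-n}\nabla P)=v^{1-n}\big(|\nabla^2v-Pg|^2+\mathrm{Ric}(\nabla v,\nabla v)\big).$$
Since $P$ is constant, $\nabla^2v=Pg$.

By (10), $\partial_\nu v=v-1$, so $|\nabla^\Sigma v|^2=2Pv-(v-1)^2$. Therefore
$$\zeta=\frac{v-1-P}{\sqrt{P^2+2P}}\quad\text{satisfies}\quad|\nabla^\Sigma\zeta|^2=1-\zeta^2\ \text{ on }\Sigma.$$
The boundary is connected, because $\mathrm{Ric}\ge0$ and $H>0$. As $\zeta|_\Sigma$ is nonconstant, its extreme values are $1$ and $-1$. The function $\arccos\zeta$ is 1-Lipschitz on $\Sigma$, so the intrinsic diameter of $\Sigma$ is at least $\pi$.

The Gauss equation gives $\sec_\Sigma\ge1$. By the maximal diameter theorem, $\Sigma$ is the unit sphere. Xia [19] proved that if $\mathrm{Ric}\ge0$ and $\mathrm{II}\ge1$, then $\lambda_1(\Sigma)\ge n-1$, with equality only for the Euclidean unit ball. So $M$ is that ball.

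Finally, $\nabla^2v=Pg$ and $|\nabla v|^2=2Pv$ give $v=\frac P2|x-x_0|^2$. Here $|x_0|>1$ because $v>0$. Conversely, the resulting functions $u$ are the known extremals on the ball [2, 9]. ∎

## 5. Proof of Theorem 3

Put $N(s)=\frac{s^q-s}{q-1}$ and $\alpha=1-1/q$. The hypotheses give $\alpha\le\frac1{n-1}$ and $q\le2$. We first show that
$$\mathcal M_\alpha(N(a),-N(b))<a-b\qquad\text{for }a>1>b>0.\tag{11}$$
Let $A=N(a)$, $B=-N(b)$ and $B_0=a^{-q}A=\int_1^as^{-q}ds$. Direct integration gives $\mathcal M_\alpha(A,B_0)=a-1$. This proves (11) when $B\le B_0$.

Suppose $B>B_0$. We have
$$B=b\int_b^1s^{q-2}ds\le b\log(1/b)\le\min\{1/e,\,1-b\}.$$
So $1-1/a\le B_0<1/e$, and hence $a<2$. Then $A=a\int_1^as^{q-2}ds<2(a-1)$. Therefore $\mathcal M_\alpha(A,B)\le(A+B)/2<a-b$, which proves (11).

Now suppose (2) has a nonconstant positive solution. A constant multiple $u$ of it satisfies $\partial_\nu u=\theta N(u)$, where $\theta=\lambda(q-1)\le\frac12$. Apply (7) with $f=\partial_\nu u$, which has mean zero and is not identically zero. By (11) and (i),
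$$\int_M|\nabla u|^2>\frac1{2\theta}\int_D(u(x)-u(Tx))\,d\mu=\frac1{2\theta}\int_\Sigma u\,\partial_\nu u\ge\int_M|\nabla u|^2.$$
This is a contradiction. ∎

## 6. Proof of Theorem 2

Let $k=n-2\ge1$ and $0<\delta<1$. Put $V(t)=\frac{1-t^2}2$ and $\varrho(t)=1+\delta t$. We obtain solutions of (2) on thin domains from solutions of
$$-(V\varrho^ku')'=\lambda\varrho^k(u^q-u)\qquad\text{on }(-1,1).\tag{12}$$
The equation is understood weakly, with solutions and test functions in
$$\mathcal H=\Big\{\varphi\in H^1_{\rm loc}(-1,1):\int_{-1}^1(V\varphi'^2+\varphi^2)<\infty\Big\}.$$

This is the space of functions in $H^1(S^2)$ that depend only on the height $t$. Polynomials are dense in it, and $\mathcal L\varphi:=-(V\varphi')'=-\frac12\Delta_{S^2}\varphi$. By elliptic regularity and the maximum principle on $S^2$, nonnegative nonzero solutions of (12) are smooth and positive on $[-1,1]$. We call a solution *nondegenerate* if its linearized equation has no nonzero solution in $\mathcal H$.

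### 6.1 A perturbation lemma

**Lemma 8.** *Let $H_j$ be Hilbert spaces with uniformly bounded linear maps $H_j\to L^p(m_j)$, for some measures $m_j$. Define $F_j:H_j\to H_j$ by*
$$\langle F_j(u),\varphi\rangle=\langle u,\varphi\rangle-\int u_+^q\varphi\,dm_j.$$
*Let $u_j$ be uniformly bounded in $H_j$ and in $L^\infty(m_j)$. Assume:*

*(A) $\|F_j(u_j)\|\to0$.*

*(B) If $\|\varphi_j\|=1$ and $\|DF_j(u_j)\varphi_j\|\to0$ along a subsequence, then $\int\varphi_j^2\,dm_j\to0$ along a further subsequence.*

*Then for large $j$, $F_j$ has a zero $\tilde u_j$ at which $DF_j$ is invertible, and $\|\tilde u_j-u_j\|\to0$.*

*Proof.* A sequence as in (B) would satisfy $1=q\int(u_j)_+^{q-1}\varphi_j^2\,dm_j+o(1)$. So no such sequence exists. The self-adjoint operators $DF_j(u_j)$ therefore have uniformly bounded inverses for large $j$.

By Hölder's inequality,
$$\|DF_j(u)-DF_j(v)\|\le C\|u_+^{p-2}-v_+^{p-2}\|_{L^{p/(p-2)}(m_j)}.$$
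So the maps $DF_j$ have a common modulus of continuity on bounded sets. Hence $u\mapsto u-DF_j(u_j)^{-1}F_j(u)$ is $\frac12$-Lipschitz on a ball of fixed radius about $u_j$, and $DF_j$ is invertible on that ball. Now use (A) and the contraction principle. ∎

### 6.2 Thin domains

**Lemma 9.** *Suppose (12) has a positive, nonconstant, nondegenerate solution $u_0$. Then (2), with the same $q$ and $\lambda$, has a nonconstant positive solution on a smooth bounded convex domain with $\mathrm{II}\ge1$.*

*Proof.* **The domains.** Use coordinates $(t,z,y)\in\mathbb R\times\mathbb R\times\mathbb R^k$. Let
$$\Omega=\{|z|<V(t),\ |y|<\varrho(t)\},\qquad L_\epsilon(t,z,y)=(\epsilon^2t,\epsilon^4z,\epsilon^3y).$$
The set $\Omega$ is bounded and convex, and contains $0$. Let $K^0_\epsilon$ be the intersection of the closed unit balls with centers
$$\Big(0,\pm\big(1-\tfrac{\epsilon^4}2\big),0\Big)\qquad\text{and}\qquad(0,0,\epsilon^3\omega)-\frac{(-\delta\epsilon,0,\omega)}{\sqrt{1+\delta^2\epsilon^2}},\quad\omega\in S^{k-1}.$$
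On bounded sets, the conditions for $L_\epsilon(t,z,y)$ to lie in these balls read
$$\mp z\le V(t)+O(\epsilon^2),\qquad y\cdot\omega\le\varrho(t)+O(\epsilon).$$
So the convex sets $L_\epsilon^{-1}K_\epsilon^0$ converge to $\overline\Omega$ in the Hausdorff distance.

To smooth them, let $\Theta(x)=\frac12\max_c(|x-c|^2-1)$, with the maximum taken over the centers. Then $\Theta-|x|^2/2$ is convex, and $|\nabla\Theta|^2=1+2\Theta$ almost everywhere. A mollification $\tilde\Theta$ satisfies $\nabla^2\tilde\Theta\ge\mathrm{Id}$ and, by Jensen's inequality, $|\nabla\tilde\Theta|^2\le1+2\tilde\Theta$. If the mollification is fine enough, $K_\epsilon=\{\tilde\Theta<0\}$ is a smooth convex domain with $\mathrm{II}\ge1$, and $\Omega_\epsilon=L_\epsilon^{-1}K_\epsilon\to\Omega$.

**Rescaling.** Pull back by $L_\epsilon$ and divide by $\epsilon^{-4}\det L_\epsilon$. The Dirichlet energy and the surface measure of $K_\epsilon$ become
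$$\mathcal E_\epsilon(u)=\int_{\Omega_\epsilon}\big(u_t^2+\epsilon^{-4}u_z^2+\epsilon^{-2}|\nabla_yu|^2\big),\qquad dm_\epsilon=\big(\nu_z^2+\epsilon^2|\nu_y|^2+\epsilon^4\nu_t^2\big)^{1/2}d\sigma,$$
where $\nu$ and $\sigma$ now refer to $\partial\Omega_\epsilon$. Give $H_\epsilon=H^1(\Omega_\epsilon)$ the norm defined by $\|u\|_\epsilon^2=\mathcal E_\epsilon(u)+\lambda\int u^2dm_\epsilon$.

Let $\Psi_\epsilon:\Omega\to\Omega_\epsilon$ be the radial map that is linear on each ray from $0$. These maps are uniformly bi-Lipschitz and converge uniformly to the identity. The gradients of the convex gauge functions of $\Omega_\epsilon$ converge wherever the gauge of $\Omega$ is differentiable. Consequently $D\Psi_\epsilon\to\mathrm{Id}$ almost everywhere. Likewise, the pullback of $m_\epsilon$ has a bounded density on $\partial\Omega$ that converges almost everywhere to $|\nu_z|$.

For functions of $t$ alone, with $c_k$ twice the volume of the unit ball of $\mathbb R^k$,
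$$\int_\Omega\varphi=c_k\int_{-1}^1\varphi V\varrho^k,\qquad\int_{\partial\Omega}\varphi\,|\nu_z|\,d\sigma=c_k\int_{-1}^1\varphi\varrho^k.\tag{13}$$
The mass of $m_\epsilon$ is thus bounded below. By the Poincaré and trace inequalities on $\Omega$, the norm $\|\varphi\|_\epsilon$ uniformly controls $\|\varphi\circ\Psi_\epsilon\|_{H^1(\Omega)}$ and $\|\varphi\|_{L^p(m_\epsilon)}$.

**Compactness.** Suppose $\|\varphi_\epsilon\|_\epsilon\le1$ and $\epsilon\to0$. Along a subsequence, $\varphi_\epsilon\circ\Psi_\epsilon$ converges to some $\varphi$, weakly in $H^1(\Omega)$ and strongly in $L^2(\partial\Omega)$. Also $(\nabla\varphi_\epsilon)\circ\Psi_\epsilon\rightharpoonup\nabla\varphi$. The energy bound gives $\varphi_z=0$ and $\nabla_y\varphi=0$, so $\varphi=\varphi(t)\in\mathcal H$. For smooth $\chi(t)$, (13) gives
$$\mathcal E_\epsilon(\varphi_\epsilon,\chi)\to c_k\!\int V\varrho^k\varphi'\chi',\quad\int\varphi_\epsilon\chi\,dm_\epsilon\to c_k\!\int\varrho^k\varphi\chi,\quad\int\varphi_\epsilon^2\,dm_\epsilon\to c_k\!\int\varrho^k\varphi^2.\tag{14}$$

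**The solution.** Extend $u_0$ to a smooth positive function of $t$ near $[-1,1]$. Apply Lemma 8 at $u_0$, with the spaces $H_\epsilon$ and the measures $\lambda m_\epsilon$.

By (12) and (14), $\langle F_\epsilon(u_0),\varphi_\epsilon\rangle\to0$ for every bounded sequence $\varphi_\epsilon$. This is (A). In the situation of (B), (14) shows that the limit $\varphi$ solves the linearization of (12) at $u_0$. Hence $\varphi=0$, and (B) follows from the last limit in (14).

We obtain zeros $u_\epsilon$ with $\|u_\epsilon-u_0\|_\epsilon\to0$. Testing with the negative part shows $u_\epsilon\ge0$. The $L^2(m_\epsilon)$ distance from $u_0$ to the constants stays bounded below, so $u_\epsilon$ is nonconstant for small $\epsilon$. Then $\lambda^{1/(q-1)}u_\epsilon\circ L_\epsilon^{-1}$ is the required solution on $K_\epsilon$. ∎

It remains to find nondegenerate nonconstant solutions of (12).

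### 6.3 Part (a)

Take $\lambda=\frac1{q-1}$ and $u=1+w$. With $N$ as in Section 5, equation (12) becomes $\mathcal F(w,\delta)=0$, where
$$\mathcal F(w,\delta)=(\mathcal L-1)w-\frac{k\delta}{1+\delta t}Vw'-\big(N(1+w)-w\big)$$
and
$$N(1+w)-w=\frac q2w^2+\frac{q(q-2)}6w^3+O(w^4).$$

We work in Hölder spaces of rotationally symmetric functions on $S^2$. The eigenvalues of $\mathcal L$ are $j(j+1)/2$, so the kernel and cokernel of $\mathcal L-1$ are spanned by $t$. Lyapunov–Schmidt reduction gives smooth functions $w(s,\delta)$ and $\mathcal B(s,\delta)$ near $(0,0)$, vanishing at $s=0$, such that
$$\mathcal F(w,\delta)=\mathcal B\,t,\qquad\int_{-1}^1(w-st)\,t\,dt=0.$$
Simple zeros of $\mathcal B(\cdot,\delta)$ give nondegenerate solutions.

Expand in homogeneous polynomials of $(s,\delta)$. In degree one, $w_1=st$ and $\mathcal B_1=0$. In degree two, parity gives $\mathcal B_2=0$, and
$$(\mathcal L-1)w_2=k\delta sV+\tfrac q2s^2t^2.$$
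Since $\mathcal Lt^2=3t^2-1$, we find
$$w_2=A_2t^2+A_0,\qquad A_2=\frac{qs^2-k\delta s}4,\qquad A_0=-\frac{qs^2+k\delta s}4.$$
In degree three,
$$(\mathcal L-1)w_3-k\delta Vw_2'+k\delta^2stV-qst\,w_2-\tfrac{q(q-2)}6s^3t^3=\mathcal B_3\,t.$$
Multiply by $t$ and average over $[-1,1]$. The averages of $t^2$, $t^4$ and $t^2V$ are $\frac13$, $\frac15$ and $\frac1{15}$. Hence
$$\begin{aligned}10\,\mathcal B_3&=-4k\delta A_2+2k\delta^2s-qs(6A_2+10A_0)-q(q-2)s^3\\&=s\big(2qs^2+3qk\delta s+k(k+2)\delta^2\big).\end{aligned}$$
Therefore, as $\delta\to0$,
$$10\,\delta^{-3}\mathcal B(\delta X,\delta)\to X\big(2qX^2+3qkX+k(k+2)\big)\qquad\text{in }C^1_{\rm loc}(\mathbb R).$$

The quadratic factor has two simple nonzero real roots exactly when $9q^2k^2>8qk(k+2)$, that is, when $q>\frac{8n}{9(n-2)}$. In that case, for small $\delta>0$, $\mathcal B(\cdot,\delta)$ has a simple zero $s\ne0$ of order $\delta$.

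This gives a positive, nonconstant, nondegenerate solution of (12). By the implicit function theorem it persists, with these properties, for $\lambda$ near $\frac1{q-1}$. Lemma 9 proves (a).

### 6.4 Part (b)

Now $q=\frac{k+2}k$ and $0<\lambda\le\lambda_*:=k/2$. Substitute $r=\frac{1+\delta t}{1+\delta}\in[\tau,1]$, where $\tau=\frac{1-\delta}{1+\delta}$. After multiplying $u$ by a constant, (12) becomes
$$-(Wr^ku')'+\lambda r^ku=\lambda_*r^ku^q,\qquad W=\tfrac12(r-\tau)(1-r).\tag{15}$$
We let $\tau\to0$.

**Kelvin transform.** Define
$$Q(v)=\int_\tau^1(Wv'^2+\lambda_*v^2)r^kdr,\qquad(\mathcal Kv)(r)=\Big(\frac{\sqrt\tau}r\Big)^kv\Big(\frac\tau r\Big).$$
The involution $\mathcal K$ preserves $\int|v|^pr^kdr$. It also preserves $Q$. To see this, note that $\mathcal K1$ solves (15) with $\lambda=\lambda_*$ and that $W(\tau/r)=\tau r^{-2}W(r)$. Then integrate by parts and change variables.

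Moreover $\int(\mathcal Kv)^2r^k=\int\tau r^{-2}v^2r^k$. Therefore
$$\|v\|_\tau^2:=\int_\tau^1\big(W(\mathcal Kv)'^2+\lambda(\mathcal Kv)^2\big)r^kdr=Q(v)-(\lambda_*-\lambda)\int_\tau^1\frac\tau{r^2}v^2r^kdr.$$
The first expression shows that $\frac\lambda{\lambda_*}Q(v)\le\|v\|^2_\tau\le Q(v)$.

Apply Theorem 1 on the domains $K_\epsilon$ of §6.2 to smooth functions of $t$, and let $\epsilon\to0$. By (13) and density,
$$\Big(\int_\tau^1r^k\Big)^{1-2/p}\Big(\int_\tau^1|v|^pr^k\Big)^{2/p}\le\frac2kQ(v).\tag{16}$$
So $\|\cdot\|_\tau$ controls the $L^p(r^kdr)$ norm, uniformly for $\tau\le\frac12$.

We apply Lemma 8 at the function $1$, with these norms and the measures $\lambda_*r^kdr$ on $[\tau,1]$. Zeros $v$ of $F_\tau$ are nonnegative, and $\mathcal Kv$ then solves (15).

**Condition (A).** We have $\langle F_\tau(1),\varphi\rangle=-(\lambda_*-\lambda)\int\tau r^{-2}\varphi\,r^kdr$. The conjugate exponent satisfies $p'<2\le k+1$, so
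$$\int_\tau^1(\tau r^{-2})^{p'}r^kdr\le C\big(\tau^{p'}|\log\tau|+\tau^{k+1-p'}\big)\to0.\tag{17}$$
With (16), this proves (A).

**Condition (B).** Let $\varphi_\tau$ be as in (B), extended by zero to $(0,1)$. A subsequence converges locally uniformly on $(0,1)$ to some $\varphi$. By (16) the convergence also holds in $L^2(r^kdr)$.

Test $DF_\tau(1)\varphi_\tau$ against a polynomial $\chi$ and integrate by parts. The functions $r^{-k}(Wr^k\chi')'$ are uniformly bounded on $[\tau,1]$, because $0\le W/r\le\frac12$. Using (17) and $\lambda_*(q-1)=1$, we obtain
$$\int_0^1\varphi\,(\mathcal L_0\chi-\chi)\,r^kdr=0,\qquad\mathcal L_0\chi=-\tfrac12r^{-k}\big(r^{k+1}(1-r)\chi'\big)'.$$
Now
$$\mathcal L_0r^j=\tfrac{j(j+k+1)}2r^j-\tfrac{j(j+k)}2r^{j-1},$$
and $j(j+k+1)/2\ne1$ for every integer $j\ge0$. So $\mathcal L_0-1$ maps the polynomials onto themselves. Hence $\varphi=0$, which proves (B).

**Conclusion.** For small $\tau$ we obtain a nondegenerate solution $u_\tau$ of (15) with $\|u_\tau-\mathcal K1\|_{L^p(r^kdr)}\to0$. The $L^p$ norm of $\mathcal K1$ stays bounded below, while
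$$\int_\tau^1(\mathcal K1)^2r^kdr=\tau\int_\tau^1r^{k-2}dr\to0.$$
So $u_\tau$ is nonconstant for small $\tau$. Being nonnegative, it is positive. Lemma 9 proves (b). ∎
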